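\documentclass[11pt]{article}
\usepackage{amssymb,amsmath,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{dfn}[thm]{Definition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\varepsilon}
\newcommand{\Om}{\Omega}
\newcommand{\pOm}{\partial\Omega}
\newcommand{\SL}{\mathcal{S}_\Lambda}

\begin{document}

\title{Regularity of Extremal Solutions in Clamped Plate Eigenvalue Problems on General Domains}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study semi-stable solutions of $\Delta^2u=\lambda f(u)$ with the clamped boundary condition $u=\partial_\nu u=0$ on an arbitrary smooth bounded domain $\Om\subset\R^N$, where no maximum principle is available. For nondecreasing $f$ with $tf'(t)/f(t)\to\infty$, we show that these solutions obey uniform estimates near $\pOm$ in every dimension. This allows us to recover, up to an additive constant, the pointwise lower bound on $-\Delta u$ that Cowan, Esposito and Ghoussoub found for Navier conditions. We deduce that the extremal solutions are smooth in the following cases.
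\begin{itemize}
\item $f$ is convex with the above growth, and $N\le5$.
\item $f$ is increasing and log-convex on $\R$, and $N\le12$.
\item $f(t)=(1-t)^{-2}$ and $N\le7$.
\end{itemize}
In particular, the theorem of D\'avila, Dupaigne, Guerra and Montenegro for $f(t)=e^t$ on the ball holds on every smooth bounded domain, in the same optimal range $N\le12$.
\end{abstract}

\section{Introduction}

The subject of this paper is the clamped plate problem
\begin{equation*}\tag{$D_\lambda$}
\left\{\begin{array}{ll}
\Delta^2u=\lambda f(u)&\hbox{in }\Om,\\
u=\partial_\nu u=0&\hbox{on }\pOm.
\end{array}\right.
\end{equation*}
Here $\lambda\ge0$, $\Om$ is a smooth bounded domain in $\R^N$, $N\ge2$, and $f$ belongs to one of two classes:

\medskip
(R): \quad $f$ is smooth, positive, nondecreasing and convex on $\R$, $f(0)=1$, and $tf'(t)/f(t)\to\infty$ as $t\to\infty$;

\medskip
(S): \quad $f$ is smooth, positive, nondecreasing and convex on $(-\infty,1)$, $f(0)=1$, and $f'(t)/f(t)\to\infty$ as $t\nearrow1$.

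\medskip\noindent
The models are $e^t$ and $(1-t)^{-2}$. Condition (R) is stronger than superlinearity, and it excludes $(1+t)^p$. We set $a=\infty$ in case (R), $a=1$ in case (S), and $F(t)=\int_0^tf$. The question is whether the stable branch of $(D_\lambda)$ ends at a classical solution. We first describe what is known for two related problems in which the maximum principle does hold.

\subsection{The second order and Navier cases}

For $-\Delta u=\lambda f(u)$ with zero boundary values, the minimal solutions increase with $\lambda$ to an extremal solution. It is bounded for $N\le9$ when $f(t)=e^t$ \cite{CR}, and in the same optimal range for all positive, nondecreasing, convex and superlinear $f$ \cite{CFRS}.

The equation $\Delta^2u=\lambda f(u)$ with Navier conditions $u=\Delta u=0$ is a cooperative system for $(u,-\Delta u)$, and it also has a minimal branch. On general domains, the following results on its extremal solution are the closest to ours.
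\begin{itemize}
\item Cowan, Esposito and Ghoussoub \cite{CEG} proved regularity for $N\le5$ for convex superlinear $f$, and for $N\le8$ when $f(t)=e^t$.
\item For $f(t)=e^t$, Cowan and Ghoussoub \cite{CG} reached $N\le10$, and Dupaigne, Ghergu, Goubet and Warnault \cite{DGGW} reached $N\le12$. See \cite{A} for nonlinearities with conditions on $ff''/(f')^2$.
\item For $f(t)=(1-t)^{-2}$, Guo and Wei \cite{GW} obtained $N\le7$.
\end{itemize}
The idea of \cite{CEG}, inspired by \cite{S}, has two parts. One bounds $-\Delta u$ from below by a function of $u$ through the maximum principle, and one uses $\Delta u$ as a test function in the stability inequality. Both steps rely on the boundary condition $\Delta u=0$.

\subsection{The clamped case}

On a ball, the Green function of $(D_\lambda)$ is positive by Boggio's formula, and the minimal branch exists \cite{AGGM}. The critical dimensions are then known:
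\begin{itemize}
\item for $f(t)=e^t$, the extremal solution is bounded if and only if $N\le12$ \cite{DDGM};
\item for $f(t)=(1-t)^{-2}$, it is classical if and only if $N\le8$ \cite{CEGM}.
\end{itemize}
These proofs use radial symmetry. On a general domain the Green function may change sign (see \cite{GGS}), so sub- and supersolutions and moving planes are not at our disposal. Moreover, nothing is prescribed for $\Delta u$ on $\pOm$. The lack of a maximum principle is singled out in \cite{CEG} as a major obstacle for $(D_\lambda)$. For $f(t)=e^t$, we know of no regularity result on general domains beyond the range $N\le4$, which follows by testing the stability inequality with $u$.

We settle this problem for the exponential, and for all increasing log-convex nonlinearities, in Theorem \ref{twelve} and Corollary \ref{logconvex}. The new ingredient is Theorem \ref{bdry}, which excludes boundary singularities in every dimension without any comparison principle. It provides a bound for $\Delta u$ on $\pOm$, and with this bound both steps of \cite{CEG} can be carried out for clamped plates.

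By a solution we mean a function $u\in C^4(\overline\Om)$ with $\max u<a$ that satisfies $(D_\lambda)$. It is then smooth in $\overline\Om$, but it need not be positive.

\begin{dfn}
A solution $u$ of $(D_\lambda)$ is semi-stable if
\begin{equation}\label{stab}
\lambda\int_\Om f'(u)\psi^2\le\int_\Om(\Delta\psi)^2\qquad\forall\,\psi\in H^2_0(\Om).
\end{equation}
It is strictly stable if the first eigenvalue of $\Delta^2-\lambda f'(u)$ on $H^2_0(\Om)$ is positive.
\end{dfn}

By the implicit function theorem, exactly one local smooth curve of solutions passes through each strictly stable solution. This gives a substitute for the minimal branch.

\begin{dfn}
Let $[0,\lambda^*)$ be the largest interval carrying a smooth curve $\lambda\mapsto u_\lambda\in C^{4,1/2}(\overline\Om)$ of strictly stable solutions with $u_0=0$. An extremal solution is any weak limit in $H^2_0(\Om)$ of a sequence $u_{\lambda_n}$ with $\lambda_n\nearrow\lambda^*$.
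\end{dfn}

Proposition \ref{branch} shows that $\lambda^*<\infty$ and that extremal solutions exist. Our estimates apply to all semi-stable solutions, whether or not they lie on this branch. For $\Lambda\ge1$, we denote by $\SL$ the set of pairs $(\lambda,u)$ such that $\Lambda^{-1}\le\lambda\le\Lambda$ and $u$ is a semi-stable solution of $(D_\lambda)$. Constants may depend on $\Om$, $f$, $\Lambda$ and on fixed exponents, but never on $(\lambda,u)\in\SL$. We write $\delta(x)={\rm dist}(x,\pOm)$, $\Om_d=\{x\in\Om:\delta(x)<d\}$ and $\|\cdot\|$ for the $L^2$ norm. We use freely the local and global $L^p$ and Schauder estimates for the clamped bilaplacian \cite{ADN,GGS}.

\section{Boundary estimates in every dimension}

\begin{thm}\label{bdry}
Let $f$ be of type (R) or (S), and let $N\ge2$. There are $d,C>0$ such that every $(\lambda,u)\in\SL$ satisfies
\[
|u|\le\tfrac12\quad\hbox{in }\Om_{2d},\qquad\|u\|_{C^4(\overline{\Om_d})}\le C.
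\]
\end{thm}

The proof does not use the convexity of $f$. We show that, on any ball where its mean is not large, $u$ is close to a biharmonic function, and we then run a Campanato iteration. Related $\E$-regularity arguments for second order stable solutions appear in \cite{W,FF}.

The growth of $f$ enters through two inequalities, valid for all $t<a$ and $|k|\le\frac12$:
\begin{align}
f(t)&\le\E|t-k|f'(t)+C_\E\qquad\hbox{for every }\E>0,\label{g1}\\
(t-k)f(t)&\le\tfrac12(t-k)^2f'(t)+C_0\,{\bf 1}_{\{t>k\}}.\label{g2}
\end{align}
Indeed, $t-k\ge t/3$ for $t\ge3/4$. Hence there is $K_\E\in(3/4,a)$ such that $f(t)\le\E(t-k)f'(t)$ for $t\ge K_\E$, while $0<f(t)\le f(K_\E)$ for $t\le K_\E$. The constants depend only on $f$ and $\E$.

\begin{prop}\label{branch}
Let $f$ be of type (R) or (S).
\begin{enumerate}
\item Every semi-stable solution satisfies
\begin{equation}\label{energy}
\int_\Om(\Delta u)^2\le2C_0\lambda\,|\{u>0\}|.
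\end{equation}
\item We have $\lambda^*<\infty$, and extremal solutions exist.
\item If $\sup\{\max u_\lambda:\lambda^*/2\le\lambda<\lambda^*\}<a$, then every extremal solution is a classical solution of $(D_{\lambda^*})$. It is semi-stable but not strictly stable.
\end{enumerate}
\end{prop}

\begin{proof}
(1) We have $\int(\Delta u)^2=\lambda\int uf(u)$. Apply (\ref{g2}) with $k=0$, and then (\ref{stab}) with $\psi=u$.

(2) The derivative $\dot u=\partial_\lambda u_\lambda$ solves $\Delta^2\dot u-\lambda f'(u_\lambda)\dot u=f(u_\lambda)$. By strict stability,
\[
\frac{d}{d\lambda}\int_\Om F(u_\lambda)=\int_\Om f(u_\lambda)\dot u=\int_\Om\left[(\Delta\dot u)^2-\lambda f'(u_\lambda)\dot u^2\right]>0.
\]
Fix $\lambda_0\in(0,\lambda^*)$. Since $F(t)\le tf(t)$ for all $t<a$, (\ref{energy}) gives, for $\lambda\ge\lambda_0$,
\[
0<\int_\Om F(u_{\lambda_0})\le\int_\Om u_\lambda f(u_\lambda)\le2C_0|\{u_\lambda>0\}|.
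\]
Thus $|\{u_\lambda>0\}|\ge2m$ for some fixed $m>0$. Choose $0\le\varphi\in C_c^\infty(\Om)$ equal to $1$ outside a set of measure $m$. Then
\[
\lambda m\le\lambda\int_\Om f(u_\lambda)\varphi=\int_\Om\Delta u_\lambda\,\Delta\varphi\le C\sqrt\lambda .
\]
So $\lambda^*<\infty$, and the branch is bounded in $H^2_0(\Om)$ by (\ref{energy}).

(3) In this case $\Delta^2u_\lambda$ is uniformly bounded for $\lambda\ge\lambda^*/2$. By elliptic estimates, a weakly convergent sequence $u_{\lambda_n}$ converges in $C^{4,1/2}(\overline\Om)$ to a semi-stable solution. If the limit were strictly stable, the local curve through it would contain $u_{\lambda_n}$ for large $n$. It would then extend the branch beyond $\lambda^*$, which is impossible.
\end{proof}

Fix $(\lambda,u)\in\SL$. We call a ball $B_r=B_r(x_0)$, $r\le1$, \emph{admissible} in either of the following situations:
\begin{itemize}
\item[(i)] $x_0\in\pOm$, and we then put $k=0$;
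\item[(ii)] $B_r\subset\Om$, and the mean $k$ of $u$ over $B_r$ satisfies $|k|\le\frac12$.
\end{itemize}
We write $D_r=\Om\cap B_r$ and
\[
\omega(x_0,r)=\Big(r^{-N}\int_{D_r}(u-k)^2\Big)^{1/2}.
\]
For balls contained in $\Om$ we use this notation whatever the size of the mean $k$.

\begin{lemma}\label{cacc}
If $B_r(x_0)$ is admissible, then
\[
\lambda\int_{D_{r/2}}f'(u)(u-k)^2\le Cr^{N-4}\left(\omega(x_0,r)^2+r^4\right).
\]
\end{lemma}

\begin{proof}
Let $z=u-k$, and let $\|z\|$ denote its norm in $L^2(D_r)$. Take $\eta=\chi^2$, where $\chi\in C_c^\infty(B_r)$, $0\le\chi\le1$, $\chi=1$ on $B_{r/2}$ and $|\nabla^j\chi|\le Cr^{-j}$ for $j\le4$. In both cases $\eta z$ and $\eta^2z$ belong to $H^2_0(\Om)$, and the integrations by parts below produce no boundary terms. As in \cite{WY}, we start from the identity
\[
(\Delta(\eta z))^2=\Delta z\,\Delta(\eta^2z)+(2\nabla\eta\cdot\nabla z+z\Delta\eta)^2-2z\Delta z\,|\nabla\eta|^2 .
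\]
Set $E=\int(\Delta(\eta z))^2$. We have $|\nabla\eta|^2\le Cr^{-2}\eta$ and
\[
-2\int z\Delta z\,|\nabla\eta|^2=2\int|\nabla z|^2|\nabla\eta|^2-\int z^2\Delta|\nabla\eta|^2.
\]
Therefore
\[
E\le\lambda\int f(u)z\eta^2+Cr^{-2}\int\eta|\nabla z|^2+Cr^{-4}\|z\|^2.
\]
By (\ref{g2}) and (\ref{stab}) with $\psi=\eta z$, the first term on the right is at most $\frac12E+Cr^N$. For the second term we use
\[
\int\eta|\nabla z|^2=\frac12\int z^2\Delta\eta-\int z\,\Delta(\eta z)\le Cr^{-2}\|z\|^2+\|z\|E^{1/2}.
\]
Young's inequality gives $E\le C(r^{-4}\|z\|^2+r^N)$. Finally, $\lambda\int f'(u)\eta^2z^2\le E$ by (\ref{stab}).
\end{proof}

\begin{lemma}\label{decay}
There are $\theta\in(0,\frac18]$, $r_0\in(0,1]$ and $C>0$ such that, for every admissible ball with $r\le r_0$,
\[
\omega(x_0,\theta r)\le\tfrac12\theta^{1/2}\omega(x_0,r)+Cr^2.
\]
\end{lemma}

\begin{proof}
Write $\omega=\omega(x_0,r)$ and $z=u-k$. Let $y\in H^2_0(D_{r/2})$ be defined by
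\[
\int\Delta y\,\Delta\varphi=\lambda\int f(u)\varphi\qquad\forall\,\varphi\in H^2_0(D_{r/2}).
\]
Extended by zero, $y$ is a test function for (\ref{stab}), and $\|y\|\le Cr^2\|\Delta y\|$. Let $0<\E\le1$. Using (\ref{g1}), the Cauchy--Schwarz inequality, (\ref{stab}) with $\psi=y$, and Lemma \ref{cacc}, we get
\begin{align*}
\|\Delta y\|^2=\lambda\int f(u)y
&\le\E\Big(\lambda\int_{D_{r/2}}f'(u)z^2\Big)^{1/2}\Big(\lambda\int f'(u)y^2\Big)^{1/2}+C_\E\int|y|\\
&\le\left(C\E r^{\frac N2-2}(\omega+r^2)+C_\E r^{\frac N2+2}\right)\|\Delta y\|.
\end{align*}
Here and below, $C$ is independent of $\E$ and $\theta$. It follows that
\begin{equation}\label{y}
r^{-N/2}\|y\|\le C\E\omega+C_\E r^2.
\end{equation}

The function $h=z-y$ is biharmonic in $D_{r/2}$. In case (i), it also satisfies the clamped conditions on $\pOm\cap B_{r/2}$. If $r_0$ is small, the rescaled boundaries $r^{-1}(\pOm-x_0)\cap B_1(0)$ are uniformly smooth graphs. The local estimates for biharmonic functions, in the interior or up to the boundary, then give
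\[
\sup_{D_{r/4}}|\nabla h|\le Cr^{-1-N/2}\|h\|_{L^2(D_{r/2})}\le Cr^{-1}(\omega+C_\E r^2).
\]
Let $\theta\le\frac18$. In case (i), joining a point to its nearest boundary point shows that $|h|\le C\theta(\omega+C_\E r^2)$ on $D_{\theta r}$. In case (ii) the same bound holds for $|h-h(x_0)|$, and the mean minimizes the $L^2$ distance to the constants. In both cases (\ref{y}) yields
\[
\omega(x_0,\theta r)\le C\theta(\omega+C_\E r^2)+\theta^{-N/2}(C\E\omega+C_\E r^2).
\]
Choose $\theta$ so that $C\theta\le\frac14\theta^{1/2}$, and then $\E$ so that $C\E\theta^{-N/2}\le\frac14\theta^{1/2}$.
\end{proof}

\noindent{\bf Proof of Theorem \ref{bdry}.}
In terms of $W(x_0,r)=r^{-1/2}\omega(x_0,r)$, Lemma \ref{decay} implies
\begin{equation}\label{W}
W(x_0,\theta r)\le\tfrac12W(x_0,r)+C
\end{equation}
for admissible balls with $r\le r_0$. Balls centered on $\pOm$ are always admissible, and $W(x_0,r_0)\le C$ by (\ref{energy}). Iterating (\ref{W}), we obtain
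\begin{equation}\label{bdecay}
r^{-N}\int_{\Om\cap B_r(x_0)}u^2\le Cr\qquad\hbox{for }x_0\in\pOm,\ 0<r\le r_0.
\end{equation}

Now take $x\in\Om$ with $r:=\delta(x)\le r_0/2$. Let $r_j=\theta^jr$, and let $k_j$ be the mean of $u$ over $B_{r_j}(x)$. The ball $B_r(x)$ lies in a ball of radius $2r$ centered on $\pOm$. So (\ref{bdecay}) gives $|k_0|\le Cr^{1/2}$ and $W(x,r)\le C$.

Suppose that $|k_i|\le\frac12$ for all $i\le j$. Then (\ref{W}) shows that $W(x,r_i)\le C$ for $i\le j$, with $C$ independent of $j$. Hence $|k_{i+1}-k_i|\le C\omega(x,r_i)\le Cr_i^{1/2}$ for $i\le j$. Summing, we find
\[
|k_{j+1}|\le C_*r^{1/2},
\]
where $C_*$ is independent of $j$ and $x$, and is large enough to give the same bound for $k_0$. Choose $d\le r_0/4$ with $C_*(2d)^{1/2}\le\frac12$. For $x\in\Om_{2d}$, induction gives $|k_j|\le\frac12$ for all $j$, and so $|u(x)|\le\frac12$.

Thus $u$ and $\Delta^2u$ are uniformly bounded in $\Om_{2d}$. The local $L^p$ and Schauder estimates up to the boundary give the bound in $C^4(\overline{\Om_d})$. \hfill$\Box$

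\medskip
From now on we fix $\chi\in C_c^\infty(\Om)$ with $0\le\chi\le1$ and $\chi=1$ in a neighborhood of $\Om\setminus\Om_d$. Taking $\psi=\chi$ in (\ref{stab}) and using Theorem \ref{bdry}, we get
\begin{equation}\label{fprime}
\int_\Om f'(u)\le C.
\end{equation}

\section{A general regularity result for low dimensions}

\begin{thm}\label{five}
Let $f$ be of type (R). Then $\|f(u)\|_{L^q(\Om)}\le C$ on $\SL$ for every $1\le q<\frac N{N-2}$. If $N\le5$, then $\|u\|_\infty\le C$ on $\SL$ and every extremal solution is classical.
\end{thm}

The proof rests on the next two lemmas, which are the clamped versions of Lemmas 3.2 and 3.3 of \cite{CEG}. The first one is also used in the later sections.

\begin{lemma}\label{point}
Let $f$ be of type (R) or (S). There is a constant $M>0$ such that, for every $(\lambda,u)\in\SL$, the function $v:=M-\Delta u$ satisfies
\begin{equation}\label{pw}
v\ge1\quad\hbox{and}\quad v\ge\sqrt{2\lambda F(u^+)}\qquad\hbox{in }\Om.
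\end{equation}
Moreover, $u\ge-C$ in $\Om$ and $\int_\Om v\le C$.
\end{lemma}

\begin{proof}
Fix $t_0\in(0,a)$ with $f'(t_0)\ge1$, and set $g=\sqrt{2F+1}$ on $[t_0,a)$. Then $gg'=f$. By convexity,
\[
2f'(t)F(t)\ge2\int_0^tf'f=f(t)^2-1,
\]
so that $g^3g''=(2F+1)f'-f^2\ge0$ on $[t_0,a)$.

By Theorem \ref{bdry}, we can choose $M>0$ so that $v\ge1+\sqrt\Lambda\,g(t_0)$ on $\pOm$. Since $-\Delta v=\lambda f(u)>0$, this inequality holds throughout $\Om$. This proves the first part of (\ref{pw}), and the second part on $\{u\le t_0\}$.

On the open set $U=\{u>t_0\}\Subset\Om$, the function $z=v-\sqrt\lambda\,g(u)$ satisfies
\[
-\Delta z+\sqrt\lambda\,g'(u)z=\sqrt\lambda\,Mg'(u)+\sqrt\lambda\,g''(u)|\nabla u|^2\ge0,
\]
and $z\ge0$ on $\partial U$. The maximum principle gives $z\ge0$ in $U$, which completes the proof of (\ref{pw}).

The lower bound for $u$ follows from $-\Delta u\ge-M$ in $\Om$ and $u=0$ on $\pOm$. The bound for $\int v$ follows from (\ref{energy}).
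\end{proof}

\begin{lemma}\label{diss}
Let $f$ be of type (R) or (S). Then, on $\SL$,
\[
\int_\Om f''(u)(-\Delta u)|\nabla u|^2\le C.
\]
\end{lemma}

\begin{proof}
Take $\psi=\chi\Delta u$ in (\ref{stab}). All terms supported in $\Om_d$ are bounded by Theorem \ref{bdry}, so
\[
\lambda\int_\Om f'(u)(\Delta u)^2\le\int_\Om(\Delta^2u)^2+C.
\]
On the other hand, Green's formula gives
\[
\int_\Om(\Delta^2u)^2=\lambda\int_\Om f(u)\Delta(\Delta u)
=\lambda\int_\Om\left[f'(u)(\Delta u)^2+f''(u)|\nabla u|^2\Delta u\right]+\lambda\int_{\pOm}\partial_\nu\Delta u.
\]
The boundary term is bounded, again by Theorem \ref{bdry}. Combining the two relations proves the lemma.
\end{proof}

\noindent{\bf Proof of Theorem \ref{five}.}
By (\ref{pw}), there is a constant $T$ such that $-\Delta u\ge1$ on $\{u\ge T\}$. On the complement we have $-C\le u<T$ and $-\Delta u\ge-M$. Since $\int|\nabla u|^2\le C$, Lemma \ref{diss} gives $\int f''(u)|\nabla u|^2\le C$. An integration by parts yields
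\[
\int_\Om(f'(u)-f'(0))(-\Delta u)=\int_\Om f''(u)|\nabla u|^2\le C.
\]
Using $|\Delta u|\le2M-\Delta u$, (\ref{energy}) and (\ref{fprime}), we deduce that $\int f'(u)|\Delta u|\le C$.

Hence $\Delta(f(u))=f'(u)\Delta u+f''(u)|\nabla u|^2$ is bounded in $L^1(\Om)$, while $f(u)=1$ on $\pOm$. This bounds $f(u)$ in $L^q(\Om)$ for $q<\frac N{N-2}$. If $N\le5$ we can take $q>N/4$, and $u$ is bounded in $W^{4,q}(\Om)\subset L^\infty(\Om)$. The last assertion follows from Proposition \ref{branch}. \hfill$\Box$

\section{Regularity up to the optimal dimension}

We come to our main result.

\begin{thm}\label{twelve}
Let $N\le12$, and let $f$ be of type (R) with
\begin{equation}\label{kappa1}
\liminf_{t\to\infty}\frac{F(t)f'(t)}{f(t)^2}\ge1.
\end{equation}
Then $\|u\|_\infty\le C$ on $\SL$, and every extremal solution of $(D_\lambda)$ is classical.
\end{thm}

\begin{cor}\label{logconvex}
The conclusion of Theorem \ref{twelve} holds for every smooth, increasing, log-convex $f:\R\to(0,\infty)$ with $f(0)=1$. In particular, it holds for $f(t)=e^t$.
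\end{cor}

\begin{proof}
The quotient $f'/f$ is nondecreasing and eventually positive, so (R) holds. For $t>0$ we have $f(t)-1=\int_0^t(f'/f)f\le F(t)f'(t)/f(t)$, which gives (\ref{kappa1}).
\end{proof}

Theorem \ref{twelve} will follow from an $L^q$ estimate for $\Delta u$, which also covers singular nonlinearities.

\begin{thm}\label{Lq}
Let $f$ be of type (R) or (S). Suppose that $Ff'\ge\kappa f^2$ on $[t_1,a)$ for some $\kappa>0$ and $t_1\in(0,a)$. Let $s>1$ satisfy
\begin{equation}\label{scond}
s^4<4\kappa(2s-1)(s+\kappa-1).
\end{equation}
Then $\|\Delta u\|_{L^q(\Om)}\le C$ on $\SL$ for every $q\in[1,\infty)$ with $q(N-2)\le2sN$.
\end{thm}

We first need a second order form of the stability inequality. For Navier conditions it holds without error terms \cite{CG,DGGW}. Clamped stability involves fewer test functions, and Theorem \ref{bdry} lets us make up the difference. We write $w=\sqrt{\lambda f'(u)}$.

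\begin{lemma}\label{root}
For every $\E>0$ there is $C_\E$ such that, on $\SL$,
\[
\int_\Om w\zeta^2\le(1+\E)\int_\Om|\nabla\zeta|^2+C_\E\int_\Om\zeta^2\qquad\forall\,\zeta\in H^1_0(\Om).
\]
\end{lemma}

\begin{proof}
Let $\varphi\in H^2(\Om)\cap H^1_0(\Om)$. Then $\chi\varphi\in H^2_0(\Om)$, and $w\le C$ wherever $\chi\ne1$. By (\ref{stab}),
\[
\|w\varphi\|\le\|\Delta(\chi\varphi)\|+C\|\varphi\|\le\|\Delta\varphi\|+C\|\nabla\varphi\|+C\|\varphi\|.
\]
Since $\|\nabla\varphi\|^2\le\|\Delta\varphi\|\,\|\varphi\|$, for a suitable $C_\E$ we obtain
\[
\|w\varphi\|^2\le(1+\E)^2\|\Delta\varphi\|^2+C_\E^2\|\varphi\|^2\le\|A\varphi\|^2.
\]
Here $A=-(1+\E)\Delta+C_\E$ is the positive self-adjoint operator on $L^2(\Om)$ with domain $H^2\cap H^1_0$. Thus the operator $wA^{-1}$ has norm at most $1$.

We conclude by the usual proof of the Heinz inequality. The bounded self-adjoint operator $A^{-1/2}wA^{-1/2}$ has the same nonzero spectrum as $wA^{-1}$, so its norm is at most $1$ as well. Hence $\int w\zeta^2\le\|A^{1/2}\zeta\|^2$ for all $\zeta\in H^1_0(\Om)$, which is the assertion.
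\end{proof}

\noindent{\bf Proof of Theorem \ref{Lq}.}
We test Lemma \ref{root} with a power of $v=M-\Delta u$, and with the same power of the lower bound in (\ref{pw}). The two results are then combined by H\"older's inequality. This way of combining two test functions is due to \cite{DGGW} for the exponential; see also \cite{A,AC} for other nonlinearities.

\medskip\noindent\emph{Step 1: lower order terms.}
Let $\zeta\in H^1_0(\Om)$ satisfy $0\le\zeta\le C_1v^s$, with $C_1$ fixed. Then $\int\zeta^{1/s}\le C$ by Lemma \ref{point}. Interpolate the $L^2$ norm between $L^{1/s}$ and $L^m$, where $m>2$ is such that $H^1_0\subset L^m$. Young's inequality and Lemma \ref{root} then give, for every $\E>0$,
\begin{equation}\label{low}
\int_\Om\zeta^2\le\E\int_\Om|\nabla\zeta|^2+C_\E,\qquad
\int_\Om w\zeta^2\le(1+\E)\int_\Om|\nabla\zeta|^2+C_\E.
\end{equation}
Note also that $\int w\le C$ by (\ref{fprime}).

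For $t\ge t_1$ set $\rho(t)=\sqrt{\lambda F(t)/\kappa}$. On $U=\{u>t_1\}$, the hypothesis and (\ref{pw}) give
\begin{equation}\label{rho}
\lambda f(u)\le w\rho(u),\qquad\rho(u)\le\frac v{\sqrt{2\kappa}}.
\end{equation}
We introduce
\[
X=\Big(\int_Uw\rho(u)^{2s}\Big)^{\frac1{2s}},\qquad Y=\Big(\int_\Om wv^{2s}\Big)^{\frac1{2s}},
\]
\[
b=\frac{s^2}{2s-1},\qquad c=\frac{s^2}{4\kappa(s+\kappa-1)}.
\]
Condition (\ref{scond}) says that $bc<1$. Below, $\E\in(0,1)$.

\medskip\noindent\emph{Step 2: a power of $v$.}
By Theorem \ref{bdry}, there is a constant $L$ with $v\le L$ in $\Om_d$. Let $\zeta=(v^s-L^s)^+$ and $D=\int|\nabla\zeta|^2$. Multiplying $-\Delta v=\lambda f(u)$ by $b(v^{2s-1}-L^{2s-1})^+$, we get
\[
D\le b\int_\Om\lambda f(u)v^{2s-1}\le b\int_Uw\rho(u)v^{2s-1}+C\int_\Om v^{2s}.
\]
Here we used (\ref{rho}), the bound $f(u)\le f(t_1)$ outside $U$, and $v\ge1$. Since $v^s\le\zeta+L^s$, (\ref{low}) shows that the last term is at most $\E D+C_\E$. H\"older's inequality for the measure $w\,dx$ now gives
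\begin{equation}\label{D}
(1-\E)D\le bXY^{2s-1}+C_\E.
\end{equation}
Moreover $v^{2s}\le(1+\E)\zeta^2+C_\E$, so (\ref{low}) gives $Y^{2s}\le(1+\E)^2D+C_\E$. Distinguishing the cases $Y\le1$ and $Y>1$, we arrive at
\begin{equation}\label{Y}
Y\le\frac{(1+\E)^2}{1-\E}\,bX+C_\E.
\end{equation}

\medskip\noindent\emph{Step 3: a power of $\rho(u)$.}
Let $\xi=\rho(u)^s-\rho(t_1)^s$ in $U$, and $\xi=0$ elsewhere. Then $\xi\in H^1_0(\Om)$, and (\ref{low}) applies to $\xi$ by (\ref{rho}). With
\[
\Theta(t)=s^2\int_{t_1}^t\rho^{2s-2}(\rho')^2,
\]
an integration by parts gives
\[
\int_\Om|\nabla\xi|^2=\int_U\Theta(u)(-\Delta u)\le\int_U\Theta(u)v.
\]
We have $\rho'=\lambda f/(2\kappa\rho)$. So $\rho'\rho^{1-2\kappa}$ is a positive multiple of $fF^{-\kappa}$, which is nondecreasing because $Ff'\ge\kappa f^2$. Therefore
\[
\Theta(t)\le s^2\rho'(t)\rho(t)^{1-2\kappa}\int_{t_1}^t\rho^{2s+2\kappa-3}\rho'
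\le\frac{s^2}{2(s+\kappa-1)}\,\rho'(t)\rho(t)^{2s-1}.
\]
By (\ref{rho}), $\rho'(u)\le w/(2\kappa)$. Hence $\Theta(u)\le cw\rho(u)^{2s-1}$ in $U$, and H\"older's inequality gives $\int|\nabla\xi|^2\le cX^{2s-1}Y$. Since $\rho(u)^{2s}\le(1+\E)\xi^2+C_\E$ in $U$, (\ref{low}) yields
\[
X^{2s}\le(1+\E)^2cX^{2s-1}Y+C_\E .
\]
As before, this implies
\begin{equation}\label{X}
X\le(1+\E)^2cY+C_\E.
\end{equation}

\medskip\noindent\emph{Step 4: conclusion.}
Fix $\E$ so small that $(1+\E)^4bc<1-\E$. The quantities $X$ and $Y$ are finite because $u$ is smooth, so (\ref{Y}) and (\ref{X}) give $X+Y\le C$. By (\ref{D}), $\zeta$ is bounded in $H^1_0(\Om)$. Since $v^s\le\zeta+L^s$, the Sobolev inequality bounds $v$, and hence $\Delta u$, in $L^q(\Om)$ for the stated values of $q$. \hfill$\Box$

\medskip
\noindent{\bf Proof of Theorem \ref{twelve}.}
For $\kappa=1$, condition (\ref{scond}) reads $s^3<8s-4$. It holds for $s=2.52$, since $s^3<16.01$ and $8s-4=16.16$. It therefore holds for this $s$ and some $\kappa<1$, and (\ref{kappa1}) provides a corresponding $t_1$.

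As $N\le12<4s+2$, there is $q>N/2$ with $q(N-2)\le2sN$. By Theorem \ref{Lq}, $\Delta u$ is bounded in $L^q(\Om)$. Since $u=0$ on $\pOm$, it follows that $\|u\|_\infty\le C$. Proposition \ref{branch} gives the statement on extremal solutions. \hfill$\Box$

\begin{remark}\rm
a) The dimension in Theorem \ref{twelve} is optimal. On the unit ball, with $f(t)=e^t$ and $N\ge13$, the minimal solutions are classical and semi-stable, and they increase to an unbounded function \cite{DDGM}.

b) Theorem \ref{bdry} still applies when $N\ge13$. So in every dimension, and on every smooth bounded domain, the extremal solutions are smooth in a neighborhood of $\pOm$.
\end{remark}

\section{Singular nonlinearities}

For $f(t)=(1-t)^{-2}$, problem $(D_\lambda)$ models a clamped elastic plate in an electrostatic MEMS device. Regularity then means that the plate stays away from the level $u=1$.

\begin{thm}\label{mems}
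Let $f(t)=(1-t)^{-2}$ and $N\le7$. There is $\sigma>0$ such that $\max u\le1-\sigma$ on $\SL$. In particular, every extremal solution is classical.
\end{thm}

\begin{proof}
Here $F(t)=t/(1-t)$ and $Ff'/f^2=2t$. Condition (\ref{scond}) holds for $s=4$ and $\kappa=2$, since $256<280$. It therefore holds for $s=4$ and some $\kappa<2$. As $N\le7$, Theorem \ref{Lq} applies with $q=8N/5$. Hence $u$ is bounded in $W^{2,q}(\Om)\subset C^{1,3/8}(\overline\Om)$. The pointwise bound (\ref{pw}) gives $(1-u)^{-1}\le1+F(u^+)\le1+\frac\Lambda2v^2$, and so
\begin{equation}\label{neg}
\int_\Om(1-u)^{-4N/5}\le C.
\end{equation}

We finish as in \cite[Section 6]{CEG}. Let $u(x_0)=\max u=1-\tau$; we may assume $\tau<\frac12$. Then $B_d(x_0)\subset\Om$ by Theorem \ref{bdry}, and $\nabla u(x_0)=0$. Therefore $1-u(x)\le\tau+C|x-x_0|^{11/8}$ in $B_d(x_0)$, and (\ref{neg}) implies
\[
\int_{|x|<d}\left(\tau+C|x|^{11/8}\right)^{-4N/5}dx\le C.
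\]
Since $\frac{11}8\cdot\frac45>1$, the left-hand side tends to infinity as $\tau\to0$. So $\tau$ is bounded away from zero, and Proposition \ref{branch} completes the proof.
\end{proof}

\begin{remark}\rm
Theorem \ref{mems} matches the range of \cite{GW} for Navier conditions. It is one dimension short of the optimal range $N\le8$ known on the ball \cite{CEGM}. We also do not treat $f(t)=(1+t)^p$, for which (\ref{g1}) fails for small $\E$.
\end{remark}

\end{document}
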